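\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[ruled,section]{algorithm}
\usepackage{algpseudocode}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\En}{\mathcal E}
\newcommand{\Z}{\mathbb Z}
\DeclareMathOperator{\vol}{vol}

\title{Approximate Maximum Weight Matching in Fewer Passes,\\ and a Polynomial Pass Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove new upper and lower bounds on the number of passes that a semi-streaming algorithm needs to find a $(1-\eps)$-approximate maximum weight matching. The algorithms are deterministic and apply to general $n$-vertex graphs with polynomially bounded integer weights.
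\begin{itemize}[leftmargin=*]
\item \textbf{Passes linear in $1/\eps$.}
An $O(\eps^{-1}\sqrt{\log n/\log\log n})$-pass algorithm. This improves the $O(\eps^{-1}\log n/\log\log n)$ bound of Ahn--Guha (2018) and Assadi (2024), even for unweighted bipartite graphs. It takes $o(\eps^{-2})$ passes whenever $\eps=o(\sqrt{\log\log n/\log n})$.
\item \textbf{Passes independent of $n$.}
An $O(\eps^{-2})$-pass algorithm. This saves a factor $\log(1/\eps)$ in passes and a factor $\log n$ in space over Chen (2026), and settles the weighted case of a question of Assadi.
\item \textbf{Lower bound.}
For constant $\eps$, $\Omega(\eps^{-1/2})$ passes are necessary, even for randomized algorithms on unweighted bipartite graphs. This is exponentially larger than the $\Omega(\log(1/\eps))$ bound of Liu--Naidu--Nguyen--Sundaresan (2026), and shows that the pass complexity is $\eps^{-\Theta(1)}$.
\end{itemize}
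The algorithms come from one sequence of vertex prices, for which we control both how much and how often an edge is violated. The lower bound nests Ruzsa--Szemer\'edi-type graphs so that $p$ levels lose only a constant factor in total.
\end{abstract}

\section{Introduction}

Let $G=(V,E,w)$ be a simple graph on $n$ vertices with integer weights $w_e\in[1,W]$, where $W=n^{O(1)}$. We write $\mu_w(G)$ for the largest weight of a matching and $\mu(G)$ for the largest cardinality of a matching. An \emph{$\alpha$-MWM} is a matching of weight at least $\alpha\mu_w(G)$, and an \emph{$\alpha$-MCM} is one of size at least $\alpha\mu(G)$. An MWM is a $1$-MWM.

A semi-streaming algorithm reads the edges several times in an adversarial order and, for fixed $\eps$, keeps $n\log^{O(1)}n$ bits. We ask how many passes it needs to output a $(1-\eps)$-MWM. The known algorithms fall into two families. We improve both, and then improve the lower bound.

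\paragraph{Passes independent of $n$.}
For bipartite MCM, $O(\eps^{-2})$ passes suffice~\cite{ALT21}. Assadi~\cite[Open Question~2]{Ass24} asked for the same bound in general graphs, with or without weights. Terao~\cite{Ter26} and Chen~\cite{Che26} recently obtained it for MCM. For MWM, \cite[Theorem~1.1]{Che26} uses $O(\eps^{-2}\log(1/\eps))$ passes and $O(\mu(G)\eps^{-2}\log^2n)$ bits, and \cite{Ter26} announces the same number of passes. Our first result matches the unweighted bounds of \cite{Che26} in both passes and space.

\begin{theorem}\label{thm:const}
A $(1-\eps)$-MWM of a general graph can be computed deterministically in polynomial time using $O(\eps^{-2})$ passes and $O(\mu(G)\eps^{-2}\log n)$ bits of space.
\end{theorem}

\paragraph{Passes linear in $1/\eps$.}
The algorithms of \cite{AG18,Ass24} take $O(\eps^{-1}\log n/\log\log n)$ passes in semi-streaming space. More generally, they take $O(k/\eps)$ passes with $n^{1+1/k}(\log n/\eps)^{O(1)}$ bits. For weighted graphs they are randomized. We replace the factor multiplying $1/\eps$ by its square root.

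\begin{theorem}\label{thm:sqrt}
For every integer $2\le s\le n$, a $(1-\eps)$-MWM of a general graph can be computed deterministically using
\[
O\Bigl(\frac1\eps\sqrt{\frac{\log n}{\log s}}\Bigr)\text{ passes}
\quad\text{and}\quad ns^2(\log n/\eps)^{O(1)}\text{ bits of space.}
\]
In particular, $O(\eps^{-1}\sqrt{\log n/\log\log n})$ passes suffice with $n(\log n/\eps)^{O(1)}$ bits, and $O(\sqrt k/\eps)$ passes suffice with $n^{1+1/k}(\log n/\eps)^{O(1)}$ bits.
\end{theorem}

One subroutine of this algorithm, cut sparsification, uses exhaustive search. With randomization the whole algorithm runs in polynomial time. The polynomial in its space bound is larger than that of \cite{Ass24}.

\paragraph{Lower bounds.}
Assadi and Sundaresan~\cite{AS23} proved an $\Omega(\log(1/\eps))$ pass lower bound under a hypothesis on Ruzsa--Szemer\'edi graphs. Extending the two-pass bound of \cite{KN24}, Liu, Naidu, Nguyen, and Sundaresan~\cite{LNNS26} showed unconditionally that $p$ passes cannot beat the ratio $1-3^{-p}$ by a constant. These results left open whether $O(\log(1/\eps))$ passes suffice. We show that a polynomial number is needed.

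\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. Let $p\ge1$ and $n\ge4$ satisfy $D:=(Cp^2\log\log n)^p\le\log n$. Any $p$-pass algorithm that outputs a $(1-\frac1{162p^2})$-MCM of every $n$-vertex bipartite graph with probability at least $1/2$ uses more than $n^{1+1/D}$ bits of space.
\end{theorem}

Hence algorithms with $n\log^{O(1)}n$ bits need $\Omega(\min\{\eps^{-1/2},\log\log n/\log\log\log n\})$ passes.

\paragraph{What remains open.}
We do not determine the exponent of $1/\eps$, which for constant $\eps$ now lies between $1/2$ and $2$. In particular, Theorem~\ref{thm:sqrt} misses the $O(1/\eps)$ passes asked for in \cite[Open Question~1]{Ass24} by a factor $\sqrt{\log n/\log\log n}$.

\subsection{Overview of our approach}

\paragraph{Prices and energy.}
Our algorithms build on Terao's budgeted price approach for MCM~\cite{Ter26}. It stores a growing subgraph $H$. As long as $H$ has no large matching, there are cheap vertex prices that cover all of $H$ except some edges inside small odd sets. Such prices must leave a residual on an optimal matching $M^*$ of $G$. The algorithm picks prices of minimum \emph{energy}, which is their squared norm plus a penalty on stored residuals. It then adds edges of large residual to $H$, which raises the minimum energy.

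\paragraph{Challenge 1: Weights at many scales.}
A price change matters to an edge in proportion to the weight of that edge, so no single Euclidean norm suits all edges. We give each vertex one price per weight class and charge only the largest to the budget. Class $j$ contributes its squared price divided by $2^j$ to the energy. A dual value $y$ is represented by the prices $\min\{y,2^j\}$, whose contributions form two geometric series with sum $O(y)$. The energy therefore has range $O(\mu_w(G))$, with no logarithmic loss.

\paragraph{Challenge 2: Combining two measures of progress.}
Suppose $T$ passes fail to find a large matching. Then a typical edge of $M^*$ has relative residuals $\rho_1,\dots,\rho_T$ with $\sum_t\rho_t=\Omega(\eps T)$. A greedy rule with degree-dependent thresholds turns the energy bound into $\sum_t\rho_t^2=O(1)$. Separately, reweighting violated edges ensures that only $\Lambda=O(\log n/\log s)$ of the $\rho_t$ are significant. These two facts alone give $T=O(\eps^{-2})$ and $T=O(\Lambda/\eps)$, respectively. We make them hold for the same prices, so Cauchy--Schwarz gives $\eps T=O(\sqrt\Lambda)$.

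\paragraph{Challenge 3: Nesting without exponential loss.}
The hard instance of \cite{LNNS26} has one level per pass, and only a third of each level remains relevant to the next. We use an unbalanced construction instead. The terminals of a level occupy a $\Theta(1/p)$ fraction of its new vertices, but the paths between them spread over a $1-O(1/p)$ fraction of the subinstances. After $p$ levels, half of the subinstances are still relevant. Each level costs $O(p)$ vertices per path, which gives $\eps=\Theta(p^{-2})$.

\paragraph{Comparison with prior methods.}
The budget, the energy, and the strong-convexity argument of Section~\ref{sec:framework} are weighted versions of those in \cite{Ter26}. Like \cite{Che26}, we regularize only vertex duals. The reweighting is that of \cite{Ass24}, in the style of Clarkson~\cite{Cla95}, and cut sparsifiers were used for matching in \cite{AG18}. We add the per-class prices, the bound on squared residuals, and the combination of the two analyses.

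In the lower bound, the nearly orthogonal directions come from \cite{FLN02,GKK12}, and unbalanced versions of them appear in the one-pass bound of \cite{Kap13}. The nesting follows \cite{KN24,LNNS26}. The resulting communication problem is a form of pointer chasing~\cite{NW93} and is essentially the one in \cite{LNNS26}; we include a short proof of the bound we need. The new part is the network of Section~\ref{sec:network}.

\subsection{Preliminaries}

\paragraph{Notation and assumptions.}
Logarithms are in base two. We identify a subgraph with its edge set, put $x_+=\max\{x,0\}$, and write $q(F)=\sum_{e\in F}q_e$. We may assume $1/\eps=n^{O(1)}$, since a smaller error forces an exact answer.

\paragraph{Borrowed routines.}
We use three known results.

\begin{lemma}[\cite{Edm65,CM78}]\label{lem:dual}
For every weighted graph $H$ there are values $y_v\ge0$ on vertices and $z_S\ge0$ on a laminar family of odd sets such that $y_u+y_v+\sum_{S\supseteq\{u,v\}}z_S\ge w_{uv}$ for all $uv\in H$, and $\sum_vy_v+\sum_Sz_S(|S|-1)/2=\mu_w(H)$. An MWM can be found in polynomial time and linear space.
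\end{lemma}

\begin{lemma}[\cite{FKM05}]\label{lem:onepass}
A $1/6$-MWM can be found deterministically in one pass while storing only one matching.
\end{lemma}

A \emph{$\gamma$-sparsifier} of a weighted graph is a reweighted subgraph that preserves the weight of every cut up to a factor $1\pm\gamma$.

\begin{lemma}[\cite{BK96,McG14}]\label{lem:sparsifier}
Given a stream of edges with positive integer weights bounded by $n^{O(1)}$, a $\gamma$-sparsifier can be computed deterministically in one pass using $\gamma^{-2}n\log^{O(1)}n$ bits.
\end{lemma}

This is the merge-and-reduce scheme of \cite{McG14}, which sparsifies stored graphs to accuracy $\Theta(\gamma/\log n)$ on $O(\log n)$ levels. The required sparsifiers exist by \cite{BK96}, and their weights can be rounded to $O(\log n)$ bits. They can thus be found by exhaustive search within the space bound, or by sampling in polynomial time.

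\section{A Price Framework for General Weighted Matching}\label{sec:framework}

Fix a budget $\beta\ge1$ and a power of two $\delta\le1/64$. This section describes a procedure that looks for a matching of weight nearly $\beta$. Sections~\ref{sec:const} and~\ref{sec:sqrt} give two rules for selecting the edges that it stores.

\subsection{Prices for weight classes}

An edge $e$ has \emph{class} $j=\lceil\log w_e\rceil$, so that $2^{j-1}<w_e\le2^j$. A \emph{price vector} $a$ has an entry $a_{v,j}\in[0,2^j]$ for each vertex $v$ and class $j$. Its norm, and the \emph{residual} of an edge $e=uv$ of class $j$, are
\[
\|a\|^2=\sum_{v,j}\frac{a_{v,j}^2}{2^j},\qquad r_e(a)=(w_e-a_{u,j}-a_{v,j})_+.
\]
We put $r_F(a)=\sum_{e\in F}r_e(a)$.

\begin{definition}
For $H\subseteq E$, let $\K(H)$ be the set of price vectors satisfying
\begin{align}
\sum_v\max_ja_{v,j}+\max_{\text{matching }M\subseteq H}r_M(a)&\le\beta,\label{eq:budget}\\
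\sum_{e\in H:\,e\ni v}r_e(a)/w_e&\le1/\delta\qquad\text{for all }v\in V.\label{eq:degree}
\end{align}
The \emph{energy} of $a$ is $\En_H(a)=\|a\|^2+\delta r_H(a)$, and $\Phi(H)=\min_{a\in\K(H)}\En_H(a)$.
\end{definition}

The set $\K(H)$ is compact and convex, and it shrinks as $H$ grows. Fix an MWM $M^*$ of $G$. Summing $w_e\le a_{u,j}+a_{v,j}+r_e(a)$ over $M^*$ and applying \eqref{eq:budget} to $M^*\cap H$ gives
\begin{equation}\label{eq:missing}
r_{M^*\setminus H}(a)\ge\mu_w(G)-\beta\qquad\text{for every }a\in\K(H).
\end{equation}
The next lemma bounds the energy while $H$ has no heavy matching.

\begin{lemma}\label{lem:range}
If $\mu_w(H)\le(1-2\delta)\beta$, then some $a^\circ\in\K(H)$ has $\En_H(a^\circ)\le5\beta$ and satisfies \eqref{eq:budget} and \eqref{eq:degree} with slack at least $\delta$.
\end{lemma}

\begin{proof}
Take $y,z$ from Lemma~\ref{lem:dual}. For each set $S$ with $|S|>1/\delta$, add $z_S/2$ to $y_v$ for all $v\in S$ and delete $S$. Every edge stays covered, and the cost of $S$ grows by the factor $|S|/(|S|-1)\le1/(1-\delta)$. Hence now
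\[
\sum_vy_v+\sum_Sz_S\frac{|S|-1}2\le\frac{1-2\delta}{1-\delta}\beta\le(1-\delta)\beta.
\]
Set $a^\circ_{v,j}=\min\{y_v,2^j\}$. Since edges of class $j$ have weight at most $2^j$, each $e=uv\in H$ has
\[
r_e(a^\circ)=(w_e-y_u-y_v)_+\le\sum_{S\supseteq\{u,v\}}z_S.
\]
A matching has at most $(|S|-1)/2$ edges inside $S$, so the left side of \eqref{eq:budget} is at most $(1-\delta)\beta$. By laminarity, all edges of $H$ at $v$ with positive residual lie in the largest remaining set containing $v$. So the left side of \eqref{eq:degree} is at most $1/\delta-1$.

For the energy, we have
\[
\sum_j\frac{(a^\circ_{v,j})^2}{2^j}\le\sum_{2^j\le y_v}2^j+\sum_{2^j>y_v}\frac{y_v^2}{2^j}\le4y_v,
\]
so $\|a^\circ\|^2\le4\beta$. Finally, $\delta r_H(a^\circ)\le\sum_Sz_S\cdot\delta|S|\cdot(|S|-1)/2\le\beta$.
\end{proof}

\begin{lemma}\label{lem:compute}
Suppose $\mu_w(H)\le(1-2\delta)\beta$ and $1\le T\le n^{O(1)}$. A vector $a\in\K(H)$ with $\En_H(a)\le\Phi(H)+\beta/T$ can be computed from $H$ in polynomial time using $O((|H|+1)\log n)$ bits.
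\end{lemma}

\begin{proof}
If no edge of $H$ of class $j$ meets $v$, we may fix $a_{v,j}=0$. This leaves at most $2|H|$ variables. Let $g(a)$ be the largest value of left side minus right side among \eqref{eq:budget} and \eqref{eq:degree}. Put $\lambda=1/(10T)$ and
\[
\Psi(a)=\En_H(a)+\frac{6\beta}{\lambda\delta}\,(g(a)+\lambda\delta)_+.
\]
If $a^*$ attains $\Phi(H)$, then $(1-\lambda)a^*+\lambda a^\circ$ has $g\le-\lambda\delta$ by convexity, and hence $\Psi\le\Phi(H)+\beta/(2T)$. So a price vector that minimizes $\Psi$ up to $\beta/(2T)$ has $\Psi(a)\le\Phi(H)+\beta/T\le6\beta$. This forces $g(a)\le0$ and gives the energy bound.

The function $\Psi$ is convex and $n^{O(1)}$-Lipschitz on a box of diameter $n^{O(1)}$. A subgradient requires one MWM computation in $H$. The projected subgradient method, with iterates rounded to a fine inverse-polynomial grid, therefore finds such a vector in polynomially many steps and linear space.
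\end{proof}

\subsection{Progress for a fixed budget}

The procedure has two ingredients left open: the number of passes $T$, and the \emph{selection rule} used in line~\ref{line:pass}.

\begin{algorithm}[H]
\caption{Search with budget $\beta$ and accuracy $\delta$}\label{alg:search}
\begin{algorithmic}[1]
\State $H_0\gets\varnothing$.
\For{$t=0,\dots,T-1$}
\State Compute $a^t\in\K(H_t)$ with $\En_{H_t}(a^t)\le\Phi(H_t)+\beta/T$, using Lemma~\ref{lem:compute}.
\State In one pass, select edges of $E\setminus H_t$ and add them to $H_t$ to form $H_{t+1}$.\label{line:pass}
\If{$\mu_w(H_{t+1})>(1-2\delta)\beta$}
\State \Return an MWM of $H_{t+1}$.
\EndIf
\EndFor
\State \Return failure.
\end{algorithmic}
\end{algorithm}

For $Q\subseteq E$, let $d_{v,j}(Q)$ count the edges of $Q$ of class $j$ at $v$. Define the \emph{load} of $Q$ as $L(Q)=\sum_{v,j}2^jd_{v,j}(Q)^2$. The following lemma says that a failed run cannot keep finding edge sets of large residual and small load.

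\begin{lemma}\label{lem:progress}
If Algorithm~\ref{alg:search} fails, then for any sets $Q_t\subseteq H_{t+1}\setminus H_t$,
\[
\sum_{t=0}^{T-1}\Bigl(\delta r_{Q_t}(a^t)-\frac{\delta^2}2L(Q_t)\Bigr)\le6\beta.
\]
\end{lemma}

\begin{proof}
In a failed run, Lemma~\ref{lem:range} applies to all of $H_0,\dots,H_T$. Fix $t$, let $b$ attain $\Phi(H_{t+1})$, and put $\Delta=b-a^t$. The midpoint of $a^t$ and $b$ lies in $\K(H_t)$. The parallelogram law and the convexity of residuals give
\[
\Phi(H_t)\le\tfrac12\En_{H_t}(a^t)+\tfrac12\En_{H_t}(b)-\tfrac14\|\Delta\|^2.
\]
Thus $\En_{H_t}(b)\ge\Phi(H_t)-\beta/T+\frac12\|\Delta\|^2$. For the new edges, the AM--GM inequality gives
\[
\delta r_{Q_t}(b)\ge\delta r_{Q_t}(a^t)-\sum_{v,j}\delta d_{v,j}(Q_t)|\Delta_{v,j}|
\ge\delta r_{Q_t}(a^t)-\frac{\delta^2}2L(Q_t)-\frac12\|\Delta\|^2.
\]
Since $\Phi(H_{t+1})\ge\En_{H_t}(b)+\delta r_{Q_t}(b)$, the $t$-th summand is at most $\Phi(H_{t+1})-\Phi(H_t)+\beta/T$. Sum over $t$ and use $\Phi(H_0)=0$ and $\Phi(H_T)\le5\beta$.
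\end{proof}

\subsection{Changing the budget}

Call a choice of $T$ and a selection rule \emph{sound} if Algorithm~\ref{alg:search} never fails when $\beta\le(1-18\delta)\mu_w(G)$.

\begin{lemma}\label{lem:outer}
Given a sound choice for every $\delta$, a $(1-\eps)$-MWM can be found with one initial pass and $O(1)$ runs of Algorithm~\ref{alg:search} for each $\delta=1/64,1/128,\dots$, down to $\delta=\Theta(\eps)$.
\end{lemma}

\begin{proof}
Start with a $1/6$-MWM $M$ from Lemma~\ref{lem:onepass}, and stop if it is empty. For each $\delta$, run the algorithm with $\beta=(1+4\delta)w(M)$ and replace $M$ by its output, repeating until a run fails. A success multiplies $w(M)$ by at least $(1-2\delta)(1+4\delta)\ge1+\delta$. A failure implies $(1+4\delta)w(M)>(1-18\delta)\mu_w(G)$, and so $w(M)\ge(1-22\delta)\mu_w(G)$.

Hence the first value of $\delta$ needs $O(1)$ runs. Every later value starts with $w(M)\ge(1-44\delta)\mu_w(G)$ and also needs $O(1)$ runs. We stop after the first value with $22\delta\le\eps$.
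\end{proof}

\section{Passes Independent of $n$}\label{sec:const}

The first selection rule stores one matching per pass.

\begin{proof}[Proof of Theorem~\ref{thm:const}]
Set $T=6/\delta^2$. In pass $t$, select a $1/6$-MWM $Q_t$ of $E\setminus H_t$ under the weights $r_e(a^t)$, using Lemma~\ref{lem:onepass}.

Suppose $\beta\le(1-18\delta)\mu_w(G)$. Then \eqref{eq:missing} gives $r_{Q_t}(a^t)\ge3\delta\mu_w(G)$. Since $Q_t$ is a matching, $L(Q_t)\le4w(Q_t)\le4\mu_w(G)$. Each summand in Lemma~\ref{lem:progress} is therefore at least $\delta^2\mu_w(G)$. A failure would give $6\mu_w(G)\le6\beta$, which is false. So the rule is sound.

In Lemma~\ref{lem:outer}, the pass counts form a geometric series with sum $O(\eps^{-2})$. Each run stores at most $T\mu(G)$ edges and only the current price vector. Lemmas~\ref{lem:dual} and~\ref{lem:compute} give the space and time bounds.
\end{proof}

\section{Passes Linear in $1/\eps$}\label{sec:sqrt}

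Call an edge \emph{violated at time $t$} if $r_e(a^t)\ge8\delta w_e$. Set
\[
\Lambda=1+\log_s(2n^2),\qquad T=\lceil3\sqrt\Lambda/\delta\rceil,\qquad\gamma=\frac{\delta^2}{4sT}.
\]
The second selection rule builds two subsets $Q_t$ and $R_t$ of $E\setminus H_t$ in the same pass, and puts $H_{t+1}=H_t\cup Q_t\cup R_t$. The first set controls the size of violations, and the second controls their number.

\subsection{Bounding squared residuals}

Start pass $t$ with $Q_t=\varnothing$. When an edge $e=uv\notin H_t$ of class $j$ arrives, add it to $Q_t$ if
\begin{equation}\label{eq:greedy}
r_e(a^t)\ge2\delta\cdot2^j\bigl(d_{u,j}(Q_t)+d_{v,j}(Q_t)+1\bigr).
\end{equation}
Since $r_e(a^t)\le2^j$, every $d_{v,j}(Q_t)$ stays below $1/\delta$. Let $B_t$ be the set of edges of $M^*\setminus H_{t+1}$ that are violated at time $t$.

\begin{lemma}\label{lem:squares}
In a failed run, $\sum_{t<T}\sum_{e\in B_t}r_e(a^t)^2/w_e\le768\beta$.
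\end{lemma}

\begin{proof}
The right side of \eqref{eq:greedy} is exactly $\delta$ times the increase in load caused by adding $e$. Hence $r_{Q_t}(a^t)\ge\delta L(Q_t)$ at the end of the pass, and Lemma~\ref{lem:progress} gives $\sum_t\delta^2L(Q_t)\le12\beta$.

Let $e=uv\in B_t$ have class $j$, and let $d_u,d_v$ be the final class-$j$ degrees of its endpoints in $Q_t$. The edge was rejected and degrees only grow, so $r_e(a^t)<2\delta2^j(d_u+d_v+1)$. It is violated, so $2\delta2^j\le4\delta w_e\le r_e(a^t)/2$. Together these give $r_e(a^t)\le4\delta2^j(d_u+d_v)$, and therefore
\[
r_e(a^t)^2/w_e\le64\delta^22^j(d_u^2+d_v^2).
\]
Because $B_t$ is a matching, the sum over $B_t$ is at most $64\delta^2L(Q_t)$.
\end{proof}

\subsection{Bounding the number of violations}

Let $f^t_e$ be the number of times in $\{0,\dots,t\}$ at which $e$ is violated, and let $q^t_e=s^{f^t_e}$ be its \emph{importance}. We keep $a^0,\dots,a^t$, so $q^t_e$ can be computed when $e$ arrives.

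Split $E\setminus H_t$ into \emph{groups} according to the class $j$ and the value $\lfloor w_e/(\delta2^j)\rfloor$. There are $O(\delta^{-1}\log n)$ groups. In pass $t$, compute a $\gamma$-sparsifier of each group under the weights $q^t$. Let $R_t$ be the set of all edges in these sparsifiers.

The next prices need not cover every edge of $R_t$. We show that constraint \eqref{eq:degree} is enough.

\begin{lemma}\label{lem:net}
For $t+1<T$, the edges of $E\setminus H_{t+1}$ that are violated at time $t+1$ have total $q^t$-weight at most $q^t(E\setminus H_t)/(sT)$.
\end{lemma}

\begin{proof}
Fix a group $E'$ of class $j$. Write $q=q^t$ and $a=a^{t+1}$, and let the sparsifier of $E'$ have edge set $R$ and weights $\tilde q$. Let $c(U)$ be the cut weight of $U$ in $(E',q)$, and put $\vol(U)=\sum_{v\in U}c(\{v\})\ge c(U)$.

The weight between disjoint sets $U,U'$ equals $\frac12(c(U)+c(U')-c(U\cup U'))$. So $\tilde q$ preserves it up to an additive $\gamma(\vol(U)+\vol(U'))$. The weight inside $U$ equals $\frac12(\vol(U)-c(U))$, and is preserved up to $\gamma\vol(U)$.

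Partition $V$ by the value $\lfloor a_{v,j}/(\delta2^j)\rfloor$ into at most $1/\delta+1$ parts. A \emph{block} consists of the edges of $E'$ between two given parts, or inside one part. Let $F$ be the union of the blocks that contain an edge violated at time $t+1$. Each part is involved in at most $1/\delta+1$ blocks, so
\[
q(F)\le\tilde q(F\cap R)+\gamma(1/\delta+1)\vol(V).
\]
Within a block, $w_{uv}-a_{u,j}-a_{v,j}$ varies by less than $3\delta2^j$. On a violated edge it is at least $4\delta2^j$. Thus every $e\in F$ has $r_e(a)\ge\delta w_e$. Since $R\subseteq H_{t+1}$, constraint \eqref{eq:degree} shows that $F\cap R$ has maximum degree at most $\delta^{-2}$. Applying the estimate for disjoint sets to the two endpoints of each edge of $F\cap R$ gives
\[
\tilde q(F\cap R)\le q(F\cap R)+\gamma\delta^{-2}\vol(V).
\]
As $\vol(V)=2q(E')$, the two displays imply $q(F\setminus R)\le4\gamma\delta^{-2}q(E')=q(E')/(sT)$. Sum over the groups.
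\end{proof}

\begin{lemma}\label{lem:count}
For $t<T$, every $e\notin H_t$ has $q^t_e\le2sn^2$, and hence $f^t_e\le\Lambda$.
\end{lemma}

\begin{proof}
Initially $q^0(E)\le sn^2/2$. By Lemma~\ref{lem:net}, $q^{t+1}(E\setminus H_{t+1})\le(1+1/T)\,q^t(E\setminus H_t)$. The claim follows from $(1+1/T)^T<4$.
\end{proof}

\subsection{Full algorithm and bounds}

\begin{proof}[Proof of Theorem~\ref{thm:sqrt}]
We show that the rule is sound. Write $\mu_w=\mu_w(G)$, and suppose a run with $\beta\le(1-18\delta)\mu_w$ fails. By \eqref{eq:missing},
\[
18\delta T\mu_w\le\sum_{t<T}\ \sum_{e\in M^*\setminus H_t}r_e(a^t).
\]
We split the terms on the right into three kinds. The terms in which $e$ is not violated at time $t$ sum to at most $8\delta T\mu_w$. The terms with $e\in H_{t+1}\setminus H_t$ sum to at most $\mu_w$, since each edge occurs at most once. All other terms have $e\in B_t$.

An edge belongs to at most $\Lambda$ of the sets $B_t$, by Lemma~\ref{lem:count} applied at the last such $t$. Cauchy--Schwarz and Lemma~\ref{lem:squares} now give
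\[
\sum_t\sum_{e\in B_t}r_e(a^t)
\le\Bigl(\sum_tw(B_t)\Bigr)^{1/2}\Bigl(\sum_t\sum_{e\in B_t}\frac{r_e(a^t)^2}{w_e}\Bigr)^{1/2}
\le\sqrt{\Lambda\mu_w\cdot768\beta}\le28\sqrt\Lambda\,\mu_w.
\]
Hence $10\delta T\le1+28\sqrt\Lambda$, which contradicts $T\ge3\sqrt\Lambda/\delta$.

By Lemma~\ref{lem:outer}, the total number of passes is $O(\sqrt\Lambda/\eps)$. The importances are polynomially bounded by Lemma~\ref{lem:count}, so Lemma~\ref{lem:sparsifier} applies. Each pass stores one price vector, $O(n\delta^{-1}\log n)$ edges in $Q_t$, and $O(\delta^{-1}\log n)$ sparsifiers with $\gamma^{-2}=O(s^2T^2\delta^{-4})$. This gives the space bound. The two special cases take $s=\lceil\log n\rceil$ and $s=\lceil n^{1/(2k)}\rceil$.
\end{proof}

\section{A Polynomial Pass Lower Bound}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Section~\ref{sec:network} builds a directed network in which every path between the terminals follows a chain of $p$ pointers. Section~\ref{sec:instance} turns it into a matching instance. Section~\ref{sec:chase} shows that $p$ passes reveal little about where the chains end. The notation is independent of the previous sections.

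\subsection{Nested networks}\label{sec:network}

Set $K=12p$ and $A=\{5,6,\dots,K-2\}$, so that $|A|/K=1-1/(2p)$. The sets $A$, $\{-1,0,1\}$, and $\{2,3,4\}$ are disjoint modulo $K$. We first construct many directions, each of which advances its own \emph{phase} and barely moves the others.

\begin{lemma}\label{lem:phases}
Let $m\ge2$ and $h\ge1$ be integers, and put $d=\lceil4K^2\ln m\rceil$. There are an abelian group $X$ of order $h(Kd)^d$, elements $v_1,\dots,v_m\in X$, and maps $\phi_1,\dots,\phi_m:X\to\Z_K$ such that for all $x\in X$:
\begin{enumerate}[label=\arabic*.,nosep]
\item $\phi_j(x+v_j)=\phi_j(x)+1$.
\item $\phi_j(x+cv_i)-\phi_j(x)\in\{-1,0,1\}$ whenever $i\ne j$ and $|c|\le K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $v_1,\dots,v_m\in\{\pm1\}^d$ at random. For $i\ne j$, Hoeffding's inequality bounds the probability of $|\langle v_i,v_j\rangle|>d/K$ by $2e^{-d/(2K^2)}\le2/m^2$. So some choice has $|\langle v_i,v_j\rangle|\le d/K$ for all pairs. On $\Z_{Kd}^d$ define
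\[
\phi_j(x)=\bigl\lfloor(\langle v_j,x\rangle\bmod Kd)/d\bigr\rfloor.
\]
Adding $v_j$ increases the inner product by exactly $d$, and adding $cv_i$ changes it by at most $d$. Finally, take the product with $\Z_h$, and let the maps ignore the new coordinate.
\end{proof}

Let $m_0=16$. For $1\le k\le p$, apply the lemma with a parameter $m_k$, fixed later, to obtain a group $X_k$. Put $P_k=|X_1|\cdots|X_k|$ and $P_0=1$.

A \emph{level-$k$ network} is a directed acyclic graph with terminal sets $S_j$ and $T_j$ for each \emph{key} $j\in[m_k]$. All these sets have the same size $F_k$.

\begin{definition}
A level-$0$ network consists of $16$ isolated vertices, with $S_j=T_j=\{j\}$ and $F_0=1$. For $k\ge1$, a level-$k$ network has the following parts for each $x\in X_k$:
\begin{itemize}[nosep]
\item a level-$(k-1)$ network $\Gamma^x$, with terminal sets $S^x_i$ and $T^x_i$;
\item two sets $I_x$ and $O_x$, each of $|A|F_{k-1}$ new vertices;
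\item a \emph{level-$k$ table} $g_x:[m_k]\to[m_{k-1}]$.
\end{itemize}
For every $x$ and $j$ with $c:=\phi_j(x)\in A$, it has all arcs
\[
\text{from }I_{x-cv_j}\text{ to }S^x_{g_x(j)}
\qquad\text{and}\qquad
\text{from }T^x_{g_x(j)}\text{ to }O_{x-(c-3)v_j}.
\]
We say that these arcs have \emph{direction} $j$. The terminal sets are
\[
S_j=\bigcup_{x:\,\phi_j(x)=0}I_x,\qquad T_j=\bigcup_{x:\,\phi_j(x)=3}O_x.
\]
\end{definition}

Only the arcs depend on the tables. No arc has two directions: a shift by $cv_j$ with $2\le c\le K-2$ changes $\phi_j$ by $c$, which no shift used by another direction can do.

By item~1 of Lemma~\ref{lem:phases}, $\phi_j$ takes every value equally often. Hence $F_k=|X_k|(|A|/K)F_{k-1}$, and
\begin{equation}\label{eq:flow}
P_p\ge F_p=(1-\tfrac1{2p})^pP_p\ge P_p/2.
\end{equation}
The number $n_k$ of vertices satisfies $n_k=|X_k|(n_{k-1}+2|A|F_{k-1})$. So $n_k/P_k\le n_{k-1}/P_{k-1}+2K$, and
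\begin{equation}\label{eq:size}
n_p\le(16+2Kp)P_p\le40p^2P_p.
\end{equation}

Each level-$0$ network inside a level-$k$ network has an \emph{address} $(x_k,\dots,x_1)$. The address selects one table at each level. Given a key $J_k=j$, apply these tables in turn to get keys $J_{k-1},\dots,J_0$. We call vertex $J_0$ of the level-$0$ network the \emph{target} of the address.

\begin{lemma}\label{lem:paths}
For every key $j$, a level-$k$ network has $F_k$ vertex-disjoint paths from $S_j$ to $T_j$. Every path from $S_j$ to $T_j$ contains exactly one level-$0$ vertex, and this vertex is the target of its address.
\end{lemma}

\begin{proof}
We use induction on $k$. The case $k=0$ is immediate.

For each $x$ with $\phi_j(x)\in A$, take $F_{k-1}$ disjoint paths in $\Gamma^x$ for the key $g_x(j)$. Each set $I_{x'}\subseteq S_j$ is completely joined, in direction $j$, to the starting points in exactly $|A|$ of these networks. Each network is joined to one such set. Since $|I_{x'}|=|A|F_{k-1}$, the paths extend disjointly to $S_j$. They extend to $T_j$ in the same way.

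Now consider any path from $S_j$ to $T_j$. It enters one network $\Gamma^x$ by an arc of some direction $i$, and leaves it by an arc of some direction $i'$. The path starts at phase $0$ and ends at phase $3$ under $\phi_j$. By Lemma~\ref{lem:phases},
\[
\phi_j(x)\in\begin{cases}A&\text{if }i=j,\\ \{-1,0,1\}&\text{if }i\ne j,\end{cases}
\qquad\text{and}\qquad
\phi_j(x)\in\begin{cases}A&\text{if }i'=j,\\ \{2,3,4\}&\text{if }i'\ne j.\end{cases}
\]
The three sets are disjoint, so $i=i'=j$. The part of the path inside $\Gamma^x$ therefore runs from $S^x_{g_x(j)}$ to $T^x_{g_x(j)}$, and the induction hypothesis applies.
\end{proof}

\subsection{The matching instance}\label{sec:instance}

\paragraph{Parameters.}
Let $s=\lceil n^{1/D}\rceil$, and set $m_k=2^{19}p^6sP_{k-1}$ for $1\le k\le p+1$. At first, take $h=1$ at every level. We check that $m_{p+1}\le n$.

The hypothesis $D\le\log n$ gives $p\le\log\log n$ and $\log m_1\le C_0p(\log n)/D$, for an absolute constant $C_0$. If $m_k\le n$, then level $k$ has $d=O(p^2\log m_k)$ and $\log(Kd)=O(\log\log n)$. Enlarging $C_0$ if necessary, we get
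\[
\log m_{k+1}=\log m_k+d\log(Kd)\le C_0p^2\log\log n\cdot\log m_k.
\]
With $C=2C_0^2$, induction gives $\log m_k\le C_0p(C_0/C)^p\log n\le\log n$ for all $k\le p+1$.

In particular, $82p^2P_p\le m_{p+1}\le n$. Now increase $h$ at level $p$ as far as $82p^2P_p\le n$ allows. This does not change $m_1,\dots,m_p$, and it ensures
\begin{equation}\label{eq:n}
82p^2P_p\le n\le164p^2P_p.
\end{equation}

\paragraph{The graph.}
Take a level-$p$ network whose table entries are independent and uniform, and an independent uniform key $J_p\in[m_p]$. Replace each vertex $u$ by an edge $u^-u^+$, and let $M_0$ be the set of these edges. Replace each arc $(u,u')$ by the edge $u^+u'^-$. Attach a new leaf to $u^-$ for each $u\in S_{J_p}$, and to $u^+$ for each $u\in T_{J_p}$. The resulting graph $G$ is bipartite and has $2n_p+2F_p\le n$ vertices. Pad it with isolated vertices.

\begin{lemma}\label{lem:decode}
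From any $(1-\frac1{162p^2})$-MCM $M$ of $G$, one can read off the targets of at least a quarter of the $P_p$ addresses.
\end{lemma}

\begin{proof}
Vertex-disjoint augmenting paths for $M_0$ correspond to vertex-disjoint paths from $S_{J_p}$ to $T_{J_p}$. So $\mu(G)=n_p+F_p$ by Lemma~\ref{lem:paths}, and this is at most $81p^2F_p$ by \eqref{eq:flow} and \eqref{eq:size}. Hence $|M|\ge|M_0|+F_p/2$.

The symmetric difference of $M$ and the fixed matching $M_0$ therefore contains at least $F_p/2\ge P_p/4$ disjoint augmenting paths for $M_0$. By Lemma~\ref{lem:paths}, their level-$0$ vertices are distinct targets.
\end{proof}

\subsection{Pointer chasing}\label{sec:chase}

We divide the edges among $p+1$ players. For $k\le p$, player $k$ holds all level-$k$ tables and the edges they define. Player $1$ also holds $M_0$. Player $p+1$ holds $J_p$ and the leaf edges. The stream lists the edges of players $1,2,\dots,p+1$ in this order.

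A deterministic $p$-pass algorithm with $sn$ bits gives a protocol in which each player, in each pass, publishes the memory state after its edges. By \eqref{eq:n}, the transcript has at most $p(p+1)sn\le328p^4sP_p$ bits.

\begin{lemma}\label{lem:chase}
Any rule that guesses the target of every address from the transcript is correct on at most a $3/32$ fraction of the addresses in expectation.
\end{lemma}

\begin{proof}
For $1\le k\le p$, let $\Pi_k$ be the transcript up to and including the message of player $k$ in pass $p-k+1$. Let $\Pi_0$ be the whole transcript. Then $\Pi_{k-1}$ extends $\Pi_k$, and the extension contains no message of player $k$.

We use the rectangle property of protocols with independent inputs. Conditioned on a prefix of the transcript, the inputs remain independent, and the law of a player's input changes only when that player speaks.

Fix an address, with keys $J_p,\dots,J_0$. Let $\Delta_k$ be the expected total variation distance between the law of $J_k$ given $\Pi_k$ and the uniform law. Player $p+1$ has not spoken in $\Pi_p$, so $\Delta_p=0$.

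Let $g$ be the level-$k$ table of the address, so that $J_{k-1}=g(J_k)$. Let $\tau_j\in[0,1]$ be the total variation distance between the law of $g(j)$ given $\Pi_k$ and the uniform law. The key $J_k$ depends only on the inputs of players $k+1,\dots,p+1$. Given $\Pi_{k-1}$, the table $g$ is therefore independent of $J_k$, and it has the same law as given $\Pi_k$. By convexity of the distance,
\begin{equation}\label{eq:step}
\Delta_{k-1}\le\mathbb E[\tau_{J_k}]
=\mathbb E\sum_j\Pr[J_k=j\mid\Pi_k]\,\tau_j
\le\Delta_k+\frac1{m_k}\sum_j\mathbb E[\tau_j].
\end{equation}

Averaged over addresses, the last term becomes an average over all table entries of player $k$. There are $m_k|X_k|\cdots|X_p|=2^{19}p^6sP_p$ such entries. They are independent, so their mutual informations with $\Pi_k$ sum to at most the length of the transcript. By Pinsker's and Jensen's inequalities, the average is at most
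\[
\sqrt{\frac{328p^4sP_p}{2^{19}p^6sP_p}}\le\frac1{32p}.
\]
Summing \eqref{eq:step} over $k$ shows that $\Delta_0$ is at most $1/32$ on average. A guess for $J_0$ based on $\Pi_0$ is correct with probability at most $1/16+\Delta_0$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Suppose an algorithm as in the theorem uses at most $n^{1+1/D}\le sn$ bits. Fix its random bits so that it succeeds with probability at least $1/2$ on our distribution. Its output is determined by its final memory state, which is part of the transcript. By Lemma~\ref{lem:decode}, the transcript then yields guesses that are correct on at least a $1/8$ fraction of the addresses in expectation. This contradicts Lemma~\ref{lem:chase}.
\end{proof}

\begin{thebibliography}{LNNS26}\small
\bibitem[AG18]{AG18} K.~J. Ahn and S.~Guha. Access to data and number of iterations: Dual primal algorithms for maximum matching under resource constraints. \emph{ACM Trans. Parallel Comput.}, 2018.
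\bibitem[ALT21]{ALT21} S.~Assadi, S.~C. Liu, and R.~E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. \emph{SOSA}, 2021.
\bibitem[AS23]{AS23} S.~Assadi and J.~Sundaresan. Hidden permutations to the rescue: Multi-pass streaming lower bounds for approximate matchings. \emph{FOCS}, 2023.
\bibitem[Ass24]{Ass24} S.~Assadi. A simple $(1-\eps)$-approximation semi-streaming algorithm for maximum (weighted) matching. \emph{SOSA}, 2024; \emph{TheoretiCS}, 2025. arXiv:2307.02968.
\bibitem[BK96]{BK96} A.~A. Bencz\'ur and D.~R. Karger. Approximating $s$--$t$ minimum cuts in $\tilde O(n^2)$ time. \emph{STOC}, 1996.
\bibitem[Che26]{Che26} J.~Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: A unified framework. arXiv:2611.02105, 2026.
\bibitem[Cla95]{Cla95} K.~L. Clarkson. Las Vegas algorithms for linear and integer programming when the dimension is small. \emph{J. ACM}, 1995.
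\bibitem[CM78]{CM78} W.~H. Cunningham and A.~B. Marsh. A primal algorithm for optimum matching. \emph{Math. Programming Study}, 1978.
\bibitem[Edm65]{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices. \emph{J. Res. Nat. Bur. Standards B}, 1965.
\bibitem[FKM+05]{FKM05} J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang. On graph problems in a semi-streaming model. \emph{Theoret. Comput. Sci.}, 2005.
\bibitem[FLN+02]{FLN02} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld, and A.~Samorodnitsky. Monotonicity testing over general poset domains. \emph{STOC}, 2002.
\bibitem[GKK12]{GKK12} A.~Goel, M.~Kapralov, and S.~Khanna. On the communication and streaming complexity of maximum bipartite matching. \emph{SODA}, 2012.
\bibitem[Kap13]{Kap13} M.~Kapralov. Better bounds for matchings in the streaming model. \emph{SODA}, 2013.
\bibitem[KN24]{KN24} C.~Konrad and K.~K. Naidu. An unconditional lower bound for two-pass streaming algorithms for maximum matching approximation. \emph{SODA}, 2024.
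\bibitem[LNNS26]{LNNS26} Y.~P. Liu, K.~Naidu, H.-A. Nguyen, and J.~Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.
\bibitem[McG14]{McG14} A.~McGregor. Graph stream algorithms: A survey. \emph{SIGMOD Record}, 2014.
\bibitem[NW93]{NW93} N.~Nisan and A.~Wigderson. Rounds in communication complexity revisited. \emph{SIAM J. Comput.}, 1993.
\bibitem[Ter26]{Ter26} T.~Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.
\end{thebibliography}
\end{document}
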